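\documentclass[11pt,leqno]{article}

\usepackage{amssymb,amsmath,amsthm}

\newcommand{\bb}[1]{\mathbb{#1}}
\newcommand{\vp}{\varepsilon}
\newcommand{\ovl}{\overline}
\newcommand{\tr}{\operatorname{tr}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{pro}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}

\theoremstyle{remark}
\newtheorem*{rk}{Remark}
\newtheorem{rem}[thm]{Remark}

\begin{document}

\title{Herz--Schur multipliers, short words and amenability}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A discrete group $G$ is shown to be amenable as soon as every Herz--Schur
multiplier on $G$ admits a Hilbert space factorization in three variables.
In Pisier's notation, $M_2(G)=M_3(G)$ iff $G$ is amenable. There is a
parallel theorem for an arbitrary pair of unital $C^*$-algebras $A,B$: the
closed spans of the words of length $\le 3$ and of length $\le 4$ in the free
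product $A*B$ have the same image in $A\otimes_{\max}B$ (or in
$A\otimes_{\min}B$) iff one of the two algebras is nuclear. In both results
the hypothesis is a mere equality of sets. No matrix norms are involved, and
bounded generation is not assumed.
\end{abstract}

\section*{Introduction}

In 1985, Bo\.zejko \cite{Bo} showed that a discrete group $G$ is amenable iff
all its Herz--Schur multipliers belong to the space $B(G)$ of coefficients of
unitary representations. Between these two classes of functions lies a scale
of spaces, which came out of Pisier's work \cite{P2,P3} on Dixmier's
unitarizability problem. A function $\varphi\colon G\to\bb C$ belongs to
$M_d(G)$ if there are Hilbert spaces $H_0,\ldots,H_d$, with $H_0=H_d=\bb C$,
and bounded maps $\xi_j\colon G\to B(H_j,H_{j-1})$ such that
\begin{equation}\label{eqM}
\varphi(t_1t_2\cdots t_d)=\xi_1(t_1)\xi_2(t_2)\cdots\xi_d(t_d)
\qquad(t_1,\ldots,t_d\in G).
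\end{equation}
Its norm is the infimum of $\prod_j\sup_t\|\xi_j(t)\|$. The Herz--Schur
multipliers form $M_2(G)$, and
\[
B(G)\subset\cdots\subset M_4(G)\subset M_3(G)\subset M_2(G).
\]
For amenable $G$ these spaces all coincide, while for the free group
$\bb F_\infty$ Pisier proved that the $M_d$ are all distinct \cite{P3}. This
raises the question whether non-amenability alone makes the scale decrease,
and first of all whether $M_2(G)=M_3(G)$ forces $G$ to be amenable.

Two neighbouring problems were settled recently. OpenAI \cite{O} (see also
\cite{Al}) proved that unitarizable discrete groups are amenable, and Dong,
Tao and Zhao \cite{DTZ} proved that a countable group is amenable iff all the
multipliers of its Fourier algebra are in $M_2(G)$. The second theorem
concerns the step above the scale. The first one concerns its bottom, since a
coefficient of a uniformly bounded representation lies in every $M_d(G)$.
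Neither separates two of the spaces $M_d(G)$. Our main result separates the
first two.

\begin{thm}\label{thm1}
For a discrete group $G$, the following are equivalent.
\begin{itemize}
\item[(i)] $G$ is amenable.
\item[(ii)] $M_2(G)=M_3(G)$.
\item[(iii)] Every Herz--Schur multiplier that lies in $\ell_p(G)$ for all
$p>3$ belongs to $M_3(G)$.
\item[(iv)] There are $C$ and $0\le\alpha<1/12$ such that, for all finitely
supported $\varphi$,
\[
\|\varphi\|_{M_3}\le C\,|\operatorname{supp}\varphi|^{\alpha}\,
\|\varphi\|_{M_2}.
\]
\item[(v)] There is $C$ such that any $f\in\bb C[G]$ written as
$f=\alpha_0D_1\alpha_1D_2\alpha_2D_3\alpha_3$ can be rewritten as
$f=\beta_0D'_1\beta_1D'_2\beta_2$ with
$\prod\|\beta_j\|\le C\prod\|\alpha_j\|$. Here the $\alpha_j,\beta_j$ are
rectangular scalar matrices and the $D_j,D'_j$ are diagonal matrices with
entries in $G$.
\end{itemize}
\end{thm}

Since $B(G)\subset M_3(G)$, this contains Bo\.zejko's theorem.

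Condition (v) says that words of length three can be shortened, and in this
form the theorem has a counterpart for pairs of unital $C^*$-algebras $A,B$.
Let $Z$ be the completion of $A\otimes B$ for some $C^*$-norm. As in
\cite{P5}, write $W_{\le d}$ for the closed subspace of $A*B$ spanned by the
products of at most $d$ elements of $A\cup B$, and let $Z_d$ be its image
under the canonical map $A*B\to Z$. If $A$ or $B$ is nuclear then $Z_3=Z$.
Conversely, Pisier \cite{P5} showed that $A$ is nuclear if
$W_{\le d}\to Z$ is a complete surjection for some $d$, provided $B$ is
``liberal''. This means that the operator spaces spanned by free generators
factor uniformly through the commutant of some representation of $B$. The
next statement makes no assumption on either algebra, and its last condition
does not presuppose that any $Z_d$ is all of $Z$.

\begin{thm}\label{thm2}
Let $A,B$ be unital $C^*$-algebras and let $Z$ be the completion of
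$A\otimes B$ for any $C^*$-norm. The following are equivalent.
\begin{itemize}
\item[(i)] $A$ or $B$ is nuclear.
\item[(ii)] $Z_3=Z$.
\item[(iii)] $Z_3=Z_4$.
\end{itemize}
\end{thm}

The two proofs follow the same plan. Shortening one explicit word shows that
sums of $n$ unitaries cannot be too small. For instance, $M_2(G)=M_3(G)$
implies
\[
\Big\|\sum\nolimits_1^n\lambda(s_i)\Big\|\ge c\,n^{2/3}
\qquad(s_1,\ldots,s_n\in G),
\]
where $\lambda$ is the left regular representation. This is much weaker than
the lower bound $n$ in Kesten's criterion. However, any spectral gap can be
amplified until the norm is at most $n^{1/2+\vp}$, and this gives a
contradiction if $G$ is not amenable.

The amplification is not new. It comes from the theory of expanders and
codes, where it is due to Ben-Aroya and Ta-Shma \cite{BT}, Ta-Shma \cite{Ta}
and, for operators, Jeronimo, Mittal, Roy and Wigderson \cite{JMRW}. We
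include a short proof of the version that we need. The word to be shortened
is modelled on the chain of Fourier matrices of Bohnenblust and Hille
\cite{BH}. Our estimate of the Herz--Schur norm is close to those given by
Littlewood functions \cite{BF2}.

\begin{rem}\label{rem1}
We reach only the first step of each scale. We do not prove that
$M_d(G)\ne M_{d+1}(G)$ for all non-amenable $G$ when $d\ge3$, nor the
corresponding statement for $Z_d$ when $d\ge4$. We also leave open the
question in \cite{P5} whether all non-nuclear $C^*$-algebras are liberal,
and Dixmier's problem for non-discrete locally compact groups.
\end{rem}

\section*{Notation and Background}

For completely bounded (c.b.) maps, the Haagerup tensor product $\otimes_h$
and $C^*$-tensor products we refer to \cite{P1}.

For $f\in\bb C[G]$, let $\|f\|_{(d)}$ be the infimum of
$\prod_0^d\|\alpha_j\|$ over all the factorizations
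$f=\alpha_0D_1\alpha_1\cdots D_d\alpha_d$ of the type described in Theorem
\ref{thm1} (v). Then
\begin{equation}\label{eqD}
\Big|\sum\nolimits_t\varphi(t)f(t)\Big|\le\|\varphi\|_{M_d}\|f\|_{(d)}.
\end{equation}
To see this, given \eqref{eqM}, replace each entry $t$ of $D_j$ by $\xi_j(t)$
and each $\alpha_j$ by $\alpha_j\otimes I_{H_j}$. In fact $M_d(G)$ is
isometrically the dual of $(\bb C[G],\|\cdot\|_{(d)})$, see \cite{P3}.

We also use two classical facts. By \cite{BF1}, $\|\varphi\|_{M_2}$ is the
c.b.\ norm of the map $\lambda(t)\mapsto\varphi(t)\lambda(t)$ on
$C^*_\lambda(G)$. If $G$ is amenable, then $M_2(G)=B(G)$ isometrically (see
\cite{Bo,P3}).

For a finite family $y=(y_i)$ of operators we put
\[
\|y\|_{OH}=\Big\|\sum y_i\otimes\ovl{y_i}\Big\|_{\min}^{1/2}.
\]
Haagerup's Cauchy--Schwarz inequality (\cite{H}, or \cite[Ch.~7]{P1}) states
that
\begin{equation}\label{eqCS}
\Big\|\sum x_i\otimes y_i\Big\|_{\min}\le\|x\|_{OH}\|y\|_{OH}.
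\end{equation}
It implies that $\|\cdot\|_{OH}$ is a norm. This norm does not change when
$y$ is multiplied by a unitary scalar matrix. Since an orthogonal projection
$P$ is the mean of the unitaries $I$ and $2P-I$, it follows that
\begin{equation}\label{eqP}
\Big\|\Big(\sum\nolimits_jP_{ij}y_j\Big)_i\Big\|_{OH}\le\|y\|_{OH}.
\end{equation}

All our upper bounds come from the following standard consequence of
\eqref{eqCS}.

\begin{lem}\label{lemcb}
Let $\tau$ be a tracial state on a $C^*$-algebra $N$, and write
$\|b\|_2=\tau(b^*b)^{1/2}$. Let $(v_i)$ be a finite family in $N$ such that
$\|\sum c_iv_i\|_2^2\le K^2\sum|c_i|^2$ for all scalars $c_i$. For any family
$y=(y_i)$ in $B(H)$, the map $w\colon N\to B(H)$ given by
$w(b)=\sum\tau(bv_i^*)y_i$ satisfies $\|w\|_{cb}\le K\|y\|_{OH}$.
\end{lem}

\begin{proof}
By duality, $\sum_i|\tau(xv_i^*)|^2\le K^2\|x\|_2^2$ for $x\in N$. Let
$b=[b_{pq}]$ be a matrix over $N$ with $\|b\|\le1$, and let $\beta_i$ be the
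scalar matrix $[\tau(b_{pq}v_i^*)]$. For a unit vector $\xi$,
\[
\sum_i\|\beta_i\xi\|^2\le K^2\sum_p\Big\|\sum_qb_{pq}\xi_q\Big\|_2^2\le K^2,
\]
and, because $\tau$ is tracial,
\[
\sum_i\|\beta_i^*\xi\|^2\le
K^2\sum_q\Big\|\sum_p\ovl{\xi_p}\,b_{pq}\Big\|_2^2\le K^2.
\]
Hence
$\|\beta\|_{OH}^2\le\|\sum\beta_i\beta_i^*\|^{1/2}
\|\sum\beta_i^*\beta_i\|^{1/2}\le K^2$.
As $[w(b_{pq})]=\sum\beta_i\otimes y_i$, we conclude by \eqref{eqCS}.
\end{proof}

\section*{Proof of the main result}

We start with the amplification lemma. The proof is the wide replacement walk
of \cite{BT,Ta,JMRW}, which becomes simple because no explicit construction
is required. In all families of group elements, repetitions are allowed.

\begin{lem}\label{lemamp}
Let $\rho$ be a unitary representation of a group $\Gamma$ on $H\neq0$.
Assume that $\|\sum_1^m\rho(g_i)\|<m$ for some $g_1,\ldots,g_m\in\Gamma$.
Then for any $\vp>0$ there are arbitrarily large $n$ and
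$s_1,\ldots,s_n\in\Gamma$ such that
\[
\Big\|\sum\nolimits_1^n\rho(s_i)\Big\|\le n^{1/2+\vp}.
\]
\end{lem}

\begin{proof}
We may assume $\vp<1/2$. Fix $0<\theta<1$ with
$\|\sum\rho(g_i)\|\le\theta m$, and an integer $t$ with
$(t-1)/(2t)>1/2-\vp$. Let $0<\eta<1$, to be chosen later, and let $\ell$ be
the least integer with $\theta^\ell\le\eta^t$. Put $S=(\bb Z/m\bb Z)^\ell$
and $g(x)=g_{x_1}\cdots g_{x_\ell}$ for $x\in S$. The operator
$R=|S|^{-1}\sum_{x\in S}\rho(g(x))$ satisfies $\|R\|\le\eta^t$.

Consider the Abelian group $V=S^t$, and set
$D=\lceil4\eta^{-2}\log(4|V|)\rceil$. There are $a_1,\ldots,a_D\in V$ such
that
\begin{equation}\label{eqbias}
\Big|D^{-1}\sum\nolimits_k\chi(a_k)\Big|\le\eta
\quad\text{for every character $\chi\ne1$ of $V$.}
\end{equation}
Indeed, choose the $a_k$ independently and uniformly. By Hoeffding's
inequality for the real and imaginary parts, \eqref{eqbias} fails with
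probability at most $4(|V|-1)e^{-D\eta^2/4}<1$.

On $\ell_2(V;H)$ define unitaries $U_1,\ldots,U_t$ and $\tau_a$ $(a\in V)$ by
\[
(U_j\xi)(v)=\rho(g(v_j))\xi(v),\qquad(\tau_a\xi)(v)=\xi(v+a),
\]
where $v=(v_1,\ldots,v_t)\in S^t$. Let $J=|V|^{-1}\sum_a\tau_a$ be the
projection onto the constant functions, which we identify with $H$. Put
$X=D^{-1}\sum_k\tau_{a_k}$ and $X_0=X-J$. By \eqref{eqbias},
$\|X_0\|\le\eta$. We claim that
\begin{equation}\label{eqT}
T=U_1X\,U_2X\cdots U_tX\quad\text{satisfies}\quad\|T\|\le2^t\eta^{t-1}.
\end{equation}

The coordinates of a uniformly distributed $v\in V$ are independent and
uniform, and they remain so if each is shifted by a constant. Therefore, for
$1\le i\le j\le t$ and arbitrary $b_i,\ldots,b_{j-1}\in V$,
\[
JU_i\tau_{b_i}U_{i+1}\cdots\tau_{b_{j-1}}U_jJ=R^{\,j-i+1}J.
\]
Now $X_0$ is a combination of translations whose coefficients add up to $0$.
So the operator $JU_iX_0U_{i+1}\cdots X_0U_jJ$ vanishes if $i<j$, and it has
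norm $\le\eta^t$ if $i=j$. Expand $T$ into $2^t$ terms using $X=J+X_0$. A term
in which $J$ occurs at least twice has one of the preceding operators as a
factor, so its norm is $\le\eta^t$. Any other term contains $X_0$ at least
$t-1$ times, so its norm is $\le\eta^{t-1}$. This proves \eqref{eqT}.

When $\eta\to0$ we have $\log|V|=t\ell\log m=O(\log(1/\eta))$, and hence
$\log D\sim2\log(1/\eta)$. By the choice of $t$, we can thus fix $\eta$ so
that
\[
2^t\eta^{t-1}<D^{-t(1/2-\vp)}.
\]
For $L\ge1$, the restriction of $JT^LJ$ to $H$ is the average of $\rho$ over
a family of $n=|V|D^{tL}$ elements of $\Gamma$, indexed by the starting point
$v$ and by the $tL$ successive translations. Its norm is at most
$(2^t\eta^{t-1})^L$, which is $\le n^{-1/2+\vp}$ for all large $L$.
\end{proof}

The next statement is valid in any group.

\begin{pro}\label{pro1}
Let $s_1,\ldots,s_n\in G$, let $r=\|\sum\lambda(s_i)\|$ and let $d\ge2$.
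There is a function $\psi$ on $G$, supported by at most $n^d$ points, such
that
\[
\|\psi\|_{M_d}\ge2^{-d/2}n^{(d-1)/2},\qquad
\|\psi\|_{M_2}\le r^{d/2},\qquad
\|\psi\|_p\le r^{2d/p}\quad(2\le p\le4).
\]
\end{pro}

\begin{proof}
For $I=(i_1,\ldots,i_d)\in\{1,\ldots,n\}^d$ put $s_I=s_{i_1}\cdots s_{i_d}$,
and let $\mu(t)$ be the number of $I$ such that $s_I=t$. Then
\[
\sum\nolimits_t\mu(t)=n^d,\qquad
\|\lambda(\mu)\|=\Big\|\Big(\sum\lambda(s_i)\Big)^d\Big\|\le r^d.
\]
Let $\omega=\exp(2\pi\sqrt{-1}/n)$. Given signs $\epsilon_j(i)=\pm1$
($j\le d$, $i\le n$), we set
\begin{equation}\label{eqc}
c_I=\epsilon_1(i_1)\cdots\epsilon_d(i_d)\,
\omega^{i_1i_2+i_2i_3+\cdots+i_{d-1}i_d},
\end{equation}
and $f=\sum_Ic_I\delta_{s_I}$. Then
$f=\alpha_0\Delta\alpha_1\cdots\Delta\alpha_d$, where $\Delta$ is the diagonal
matrix with entries $s_1,\ldots,s_n$, $\alpha_0$ is the row $(1,\ldots,1)$,
$\alpha_j=[\epsilon_j(i)\omega^{ik}]_{i,k}$ for $0<j<d$, and $\alpha_d$ is the
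column $(\epsilon_d(i))_i$. Each of these $d+1$ scalar matrices has norm
$\sqrt n$, so that
\begin{equation}\label{eqf}
\|f\|_{(d)}\le n^{(d+1)/2}.
\end{equation}

Different indices $I$ may give the same product, and the signs are there to
prevent cancellation. Choose them independently at random. Khintchine's
inequality in $L_1$, applied successively to the $d$ families together with
Minkowski's inequality, gives
$\bb E|f(t)|\ge2^{-d/2}\mu(t)^{1/2}$ for each $t$. Thus we can fix the signs
so that
\[
\sum\nolimits_t\mu(t)^{1/2}|f(t)|\ge2^{-d/2}n^d.
\]
Choose $\psi$ with $|\psi|^2=\mu$ and $\psi f\ge0$. The first estimate follows
from \eqref{eqD} and \eqref{eqf}.

For the second one, apply Lemma \ref{lemcb} to $C^*_\lambda(G)$ with its
canonical trace, taking $v_t=\lambda(t)$, $y_t=\psi(t)\lambda(t)$ and $K=1$.
By Fell's absorption principle,
\[
\|\psi\|_{M_2}^2\le
\Big\|\sum\mu(t)\lambda(t)\otimes\ovl{\lambda(t)}\Big\|
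=\|\lambda(\mu)\|\le r^d.
\]
Lastly, $\mu$ takes integer values, so for $2\le p\le4$ we have
$\|\psi\|_p^p\le\sum\mu(t)^2=\|\lambda(\mu)\delta_e\|^2\le r^{2d}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}]
If $G$ is amenable, then $M_2(G)=M_3(G)=B(G)$ isometrically. So (i) implies
(ii) and (iv). Trivially (ii) implies (iii). By the closed graph theorem and
the duality recalled after \eqref{eqD}, (ii) and (v) are equivalent. It
remains to show that (iii) and (iv) both fail when $G$ is not amenable.

In that case, by Kesten's criterion, Lemma \ref{lemamp} applies to
$\rho=\lambda$. Combining it with Proposition \ref{pro1} for $d=3$, we obtain,
for each $\vp>0$ and for arbitrarily large $n$, a function $\psi$ supported by
at most $n^3$ points with
\begin{equation}\label{eqpsi}
\|\psi\|_{M_3}\ge2^{-3/2}n,\qquad
\|\psi\|_{M_2}\le n^{(3+6\vp)/4},\qquad
\|\psi\|_p\le n^{(3+6\vp)/p}
\end{equation}
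for $2\le p\le4$.

If (iv) held, we would get $2^{-3/2}n\le Cn^{3\alpha+(3+6\vp)/4}$. Since
$\alpha<1/12$, the last exponent is $<1$ for small $\vp$, which is absurd.

Now assume (iii). The space $M_2(G)\cap\bigcap_{p>3}\ell_p(G)$ is a Fr\'echet
space, and its inclusion into $M_3(G)$ has a closed graph, since convergence
in either space implies pointwise convergence. Hence there are $C$ and
$3<p\le4$ such that
$\|\varphi\|_{M_3}\le C(\|\varphi\|_{M_2}+\|\varphi\|_p)$ on this space. This
contradicts \eqref{eqpsi} as soon as $3+6\vp<p$.
\end{proof}

\begin{rk}
The same argument works for every $d\ge3$. If $G$ is not amenable and
$\vp>0$, then for arbitrarily large $k$ there is $\psi\neq0$, supported by at
most $k$ points, with
$\|\psi\|_{M_d}\ge k^{\frac14-\frac1{2d}-\vp}\|\psi\|_{M_2}$.
\end{rk}

\section*{Short words in a tensor product of $C^*$-algebras}

We turn to Theorem \ref{thm2}. Let
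\[
X_d=A\otimes_hB\otimes_hA\otimes_h\cdots,\qquad
Y_d=B\otimes_hA\otimes_hB\otimes_h\cdots,
\]
with $d$ factors each. It is proved in \cite{P5} that, through the product
maps, $W_{\le d}$ is isomorphic to a direct sum of Haagerup tensor products of
order $\le d$, whose factors are alternately a hyperplane of $A$ and a
hyperplane of $B$. Inserting units, we see that $Z_d$ is the range of the
product map $X_d\oplus_1Y_d\to Z$. We give $Z_d$ the quotient norm, which
makes it a Banach space. The inclusion $Z_d\subset Z_{d+1}$ is contractive.

A non-nuclear $C^*$-algebra need not have any trace. The next lemma, which
assembles well known facts, provides a substitute.

\begin{lem}\label{lemred}
Let $A$ be a non-nuclear $C^*$-algebra. There are a finite von Neumann algebra
$N\ne0$, a (not necessarily unital) $*$-homomorphism
$\iota\colon N\to A^{**}$ and normal completely positive contractions
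$E_k\colon A^{**}\to N$ $(k\ge1)$ such that:
\begin{itemize}
\item[(a)] $E_k(\iota(x))\to x$ weak$^*$ for every $x\in N$;
\item[(b)] there are unitaries $g_1,\ldots,g_m\in N$ with
$\|\sum g_i\otimes\ovl{g_i}\|_{\min}<m$.
\end{itemize}
\end{lem}

\begin{proof}
By \cite{Co,CE}, $A^{**}$ is not injective. We first obtain (a) with $N$
replaced by a non-injective semifinite algebra $\widetilde M$. If the
semifinite summand of $A^{**}$ is not injective, we simply take that summand.

Otherwise the type III summand $M\subset B(H)$ is not injective. Let $\sigma$
be the modular group of a faithful normal semifinite weight on $M$. Consider
\[
\widetilde M=M\rtimes_\sigma\bb R\subset M\,\ovl\otimes\,B(L_2(\bb R)),
\]
generated on $\mathcal K=L_2(\bb R;H)$ by the operators
$(\kappa(x)\xi)(t)=\sigma_{-t}(x)\xi(t)$ and $(\lambda_s\xi)(t)=\xi(t-s)$.
This algebra is semifinite, and $\kappa(M)$ is the fixed point algebra of the
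dual action (see \cite{T}). Averaging that action with an invariant mean gives
a conditional expectation onto $\kappa(M)$, so $\widetilde M$ is not
injective. Since $M$ is properly infinite,
$M\,\ovl\otimes\,B(L_2(\bb R))$ is isomorphic to the summand $M$ of $A^{**}$.
This defines $\iota$.

Let $f_k=k^{-1/2}1_{[0,k]}$. Define isometries
$V_k\colon\mathcal K\to L_2(\bb R;\mathcal K)$ by
$(V_k\xi)(t)=f_k(t)\lambda_t^*\xi$, and put
\[
E_k(y)=V_k^*(\kappa\otimes id)(y)V_k
\qquad\big(y\in M\,\ovl\otimes\,B(L_2(\bb R))\big).
\]
If $y=x\otimes e$ with $e$ of rank one, then $E_k(y)$ has the form
$(\int h(t)\lambda_t\,dt)\,\kappa(x)\,(\int h'(t)\lambda_t^*\,dt)$ with
$h,h'\in L_1(\bb R)$. By normality, $E_k$ takes all its values in
$\widetilde M$. From $\lambda_t\kappa(x)\lambda_t^*=\kappa(\sigma_t(x))$ we
get
\[
E_k(\kappa(x)\lambda_s)=(1-|s|/k)_+\,\kappa(x)\lambda_s.
\]
So on $\widetilde M$ the map $E_k$ is the average of the dual action against a
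Fej\'er kernel, and it tends pointwise weak$^*$ to the identity. We extend
$E_k$ by $0$ on the other summand of $A^{**}$.

In both cases, the finite projections of $\widetilde M$ increase to $1$. If
all the corresponding corners were injective, $\widetilde M$ would be
injective as well. Hence some finite corner $p\widetilde Mp$ is not injective.
By \cite[Lemma 2.2]{H}, a finite von Neumann algebra which is not injective
has a nonzero central summand satisfying (b). Let $N=z\widetilde Mz$ be such
a summand of $p\widetilde Mp$. It remains to restrict $\iota$ to $N$ and to
replace $E_k$ by $zE_k(\cdot)z$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
If $A$ is nuclear, then $Z=A\otimes_{\min}B$ and the product map
$A\otimes_hB\otimes_hA\to Z$ is onto (\cite[Ch.~12]{P1}, see also \cite{P5}).
By symmetry, (i) implies (ii). Clearly (ii) implies (iii).

Assume that (iii) holds and that neither algebra is nuclear. The equality
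$Z_3=Z_4$ passes to quotients of $Z$, so we may take $Z=A\otimes_{\min}B$. By
the open mapping theorem there is $C$ such that
\begin{equation}\label{eqC}
\|x\|_{Z_3}\le C\|x\|_{Z_4}\qquad(x\in Z_4).
\end{equation}
Let $(N,\iota,E_k)$ and $(N',\iota',E'_k)$ be given by Lemma \ref{lemred} for
$A$ and $B$ respectively. (The prime in $N'$ is only a label.) Fix normal
tracial states $\tau$ on $N$ and $\tau'$ on $N'$.

We apply Lemma \ref{lemamp} to the product of the unitary groups of $N$ and
$N'$, with $\rho(u,v)=(u\otimes\ovl u)\oplus(v\otimes\ovl v)$. Its hypothesis
holds for the family of all pairs $(g_i,g'_j)$ coming from (b). Fixing
$0<\vp<1/18$, we obtain for arbitrarily large $n$ unitaries
$u_1,\ldots,u_n\in N$ and $v_1,\ldots,v_n\in N'$ such that
\[
\Big\|\sum u_i\otimes\ovl{u_i}\Big\|\le r,\qquad
\Big\|\sum v_i\otimes\ovl{v_i}\Big\|\le r,\qquad
\text{where }r=n^{1/2+\vp}.
\]
For $I=(i,j,l)$ we put $u_I=u_iu_ju_l$ and $v_I=v_iv_jv_l$. Both families have
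$OH$-norm at most $r^{3/2}$.

\medskip
\noindent{\it Step 1. Truncation of the Gram matrices.}
The matrix $\Theta=[\tau(u_Iu_J^*)]$ is positive, with $1$ on the diagonal. If
$y=\sum u_I\otimes\ovl{u_I}$, then
\[
\tr\Theta^2=\sum\nolimits_{I,J}|\tau(u_Iu_J^*)|^2
=(\tau\otimes\ovl\tau)(yy^*)\le r^6.
\]
Let $K=2r^3n^{-3/2}$ and let $P$ be the spectral projection of $\Theta$ for
$[0,K^2]$. Then $\tr(\Theta(1-P))\le r^6/K^2=n^3/4$. Put
$\tilde u_I=\sum_JP_{IJ}u_J$. The Gram matrix of this family is $\Theta P$.
Together with \eqref{eqP}, this gives
\begin{equation}\label{equ}
\Big\|\sum z_I\tilde u_I\Big\|_2^2\le K^2\sum|z_I|^2\quad(z_I\in\bb C),
\qquad\|\tilde u\|_{OH}\le r^{3/2}.
\end{equation}
Moreover the numbers $\gamma_I=\tau(u_I\tilde u_I^*)=(\Theta P)_{II}$ lie in
$[0,1]$ and add up to at least $3n^3/4$. We define $\tilde v_I$ and
$\gamma'_I$ in the same way. Then
\begin{equation}\label{eqg}
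\sum\gamma_I\gamma'_I\ge\sum(\gamma_I+\gamma'_I-1)\ge n^3/2.
\end{equation}

\medskip
\noindent{\it Step 2. A functional which is small on $Z_3$.}
Let $c_I$ be as in \eqref{eqc}, with $d=3$ and arbitrary signs. For $a\in N$
and $b\in N'$ put
\[
\varphi(a\otimes b)=\sum\nolimits_I\ovl{c_I}\,
\tau(a\tilde u_I^*)\,\tau'(b\tilde v_I^*),
\]
and let $\varphi_k=\varphi\circ(E_k\otimes E'_k)$. This is a finite sum of
products of normal functionals on $A^{**}$ and $B^{**}$. In particular it
defines a continuous functional on $Z$. We claim that
\begin{equation}\label{eqphi}
|\varphi_k(x)|\le Kr^{3/2}\|x\|_{Z_3}\qquad(x\in Z_3).
\end{equation}

Let $\pi$ be the GNS representation of $\tau$, with cyclic vector $\xi$ and
canonical conjugation $\mathcal J$. Let $\mathcal C$ be the commutant of
$\pi(N)$. Then $\varphi(a\otimes b)=\langle\pi(a)w(b)\xi,\xi\rangle$, where
\[
w(b)=\sum\nolimits_I\tau'(b\tilde v_I^*)\,\ovl{c_I}\,
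\mathcal J\pi(\tilde u_I)\mathcal J\in\mathcal C.
\]
By Lemma \ref{lemcb}, \eqref{equ} and the analogue of \eqref{equ} for
$\tilde v$, we have $\|w\|_{cb}\le Kr^{3/2}$. The map
$a\otimes y\mapsto\pi(E_k(a))y$ extends to a completely positive contraction
on $A\otimes_{\max}\mathcal C$. So, for a row $a=(a_p)$ and a column
$a'=(a'_q)$ over $A$, and a matrix $b=[b_{pq}]$ over $B$,
\[
\Big|\varphi_k\Big(\sum_{p,q}a_pa'_q\otimes b_{pq}\Big)\Big|
\le\Big\|\sum_{p,q}a_pa'_q\otimes w(E'_k(b_{pq}))\Big\|_{\max}
\le Kr^{3/2}\|a\|\,\|b\|\,\|a'\|.
\]
Thus $\varphi_k$, composed with the product map, has norm $\le Kr^{3/2}$ on
$X_3$. Exchanging the two algebras gives the same bound on $Y_3$, and
\eqref{eqphi} follows.

\medskip
\noindent{\it Step 3. Passage to $N$ and $N'$.}
Let $a$ be a row and $a'$ a square matrix over $A$, and let $b$ be a square
matrix and $b'$ a column over $B$, all of size $n$. Their alternating product
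is
\[
x=\sum\nolimits_{i,j,l}a_ia'_{jl}\otimes b_{ij}b'_l.
\]
By \eqref{eqC} and \eqref{eqphi},
\begin{equation}\label{eq4}
|\varphi_k(x)|\le CKr^{3/2}\|a\|\,\|b\|\,\|a'\|\,\|b'\|.
\end{equation}
The number $\varphi_k(x)$ makes sense for matrices over $A^{**}$ and $B^{**}$,
and it is weak$^*$ continuous in each of the four matrices separately. By
Goldstine's theorem, applied to one matrix at a time, \eqref{eq4} remains true
for such matrices. We apply it to the images under $\iota$ and $\iota'$ of
matrices over $N$ and $N'$, and let $k\to\infty$. Since $\iota$ and $\iota'$
are $*$-homomorphisms, Lemma \ref{lemred} (a) shows that \eqref{eq4} holds for
matrices over $N$ and $N'$, with $\varphi$ in place of $\varphi_k$.

\medskip
\noindent{\it Step 4. A word of length four.}
Take
\[
a_i=\epsilon_1(i)u_i,\quad b_{ij}=\omega^{ij}v_iv_j,\quad
a'_{jl}=\epsilon_2(j)\omega^{jl}u_ju_l,\quad b'_l=\epsilon_3(l)v_l.
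\]
Each of these four matrices has norm $\sqrt n$. For the two square ones, this
is because they are obtained from $[\omega^{ij}]$ by multiplying on both sides
by diagonal unitaries. Their alternating product is
$x=\sum c_Iu_I\otimes v_I$. Therefore, for every choice of signs,
\[
\Big|\sum\nolimits_{I,J}c_J\ovl{c_I}\,
\tau(u_J\tilde u_I^*)\,\tau'(v_J\tilde v_I^*)\Big|
=|\varphi(x)|\le CKr^{3/2}n^2.
\]
When we average over the signs, only the terms with $I=J$ survive. By
\eqref{eqg} and the definition of $K$, we find
\[
n^3/2\le2C\,r^{9/2}n^{1/2}=2C\,n^{11/4+9\vp/2}.
\]
Since $\vp<1/18$, the last exponent is $<3$. This is impossible for large $n$.
\end{proof}

\end{document}
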